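\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\av}[1]{\|#1\|_{\mathrm{av}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Soundness amplification by a randomized test\\ in parallel repetition of quantum arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies parallel repetition of interactive arguments when the cheating prover is a quantum computer. Each of $n$ parallel verifiers may stop at a random time and forgive the prover. If every efficient quantum prover fails the original $m$-round protocol with probability at least $\epsilon$, we show that the repeated protocol has soundness error at most $\exp[-\epsilon n/(9(m+2)^2)]$, up to a negligible term. The verifier may have private coins and may be classical or quantum, and no cryptographic assumption is added. A threshold version amplifies any inverse-polynomial gap between completeness and soundness. This answers the question whether Haitner's random termination works against quantum provers.
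\end{abstract}

\section{Introduction}

This paper concerns the reduction of the soundness error of interactive arguments, that is, of protocols whose soundness is required only against efficient provers. Suppose that a protocol has $m$ rounds and that, on a false statement, every efficient prover fails with probability at least $\epsilon$. Running $n$ sessions one after another makes cheating unlikely, but multiplies the number of rounds by $n$. Our task is to obtain an exponentially small error with the sessions run in parallel.

For classical provers the problem is well understood. Plain parallel repetition works for three-message protocols \cite{BIN} and for public-coin protocols \cite{HPWP,CL}, and it fails in general \cite{BIN,PW}. Haitner \cite{Hai} showed that it works for every protocol once each verifier is allowed to stop at random and accept. His analysis, and that of H{\aa}stad, Pass, Wikstr\"om and Pietrzak \cite{HPWP}, give the error $\exp[-\epsilon^2n/\mathrm{poly}(m)]$. Berman, Haitner and Tsfadia \cite{BHT} improved it to $\exp[-\Omega(\epsilon n/m)]$ and gave a matching example.

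These proofs copy the state of the prover in order to try many continuations of the protocol, so they do not apply to quantum provers. Bostanci, Qian, Spooner and Yuen \cite{BQSY} proved a parallel repetition theorem for three-message quantum arguments. They also compress any quantum argument to three messages, but the compressed protocol needs quantum communication even when the original one is classical. Huang and Kalai \cite{HK} treated classical verifiers that use public coins or exchange three messages. Another classical method runs the protocol under homomorphic encryption \cite{CL}. We understand that it has recently been extended to quantum provers \cite{BHKS}; it requires the encryption scheme as an additional assumption. Whether random termination works in the quantum setting was left open in \cite{BQSY}. To our knowledge, no unconditional method was known to amplify a general classical protocol against quantum provers while keeping both its number of rounds and its classical communication.

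Our starting point is the randomized test of Li, Zhu and Hayashi \cite{LZH} for sampling without replacement. They observe $n$ binary trials controlled by an adversary, forgive each failure with probability $\lambda$, and accept when at most $l$ failures remain. A trial that is held out then resembles a forgiven one. As a result, its failure probability, conditioned on acceptance, can be bounded even at an exponentially small significance level $\delta$. A parallel repetition theorem asks for a computational version of this statement. The held-out trial is a session with a real verifier, and the conditioning must be carried out by an efficient prover.

In this paper we prove such a version. We spread the probability of forgiveness over the rounds, which gives a random-terminating verifier with a threshold. From any quantum prover that passes this test with probability $\delta$, we construct a prover for one session whose failure probability is essentially at most
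\[
\bigg(\sqrt{\frac{l}{(1-\lambda)n}}+3\sqrt{\frac{\Lambda\ln\delta^{-1}}{n}}\bigg)^2,
\]
where $\Lambda$ depends only on the law of the stopping time and can be taken to be $(m+2)^2$. The first term cannot be reduced. For $l=0$ we obtain the soundness error $\exp[-\epsilon n/(9(m+2)^2)]$. This exponent is optimal up to a constant factor when $m$ is constant. When $m$ grows, it is smaller by a factor of order $m$ than the exponent of \cite{BHT} for classical provers, and we do not know whether this loss is necessary.

The proof also borrows three earlier ideas. As in \cite{Hai,HPWP}, the prover plans each move as if the real verifier were about to stop. As in \cite{BQSY}, it makes its moves by the singular vector transformation of \cite{GSLW}. Finally, we use the resolvent purification and its entropy inequality, which we know from the proof of parallel repetition for entangled games \cite{OAI}. The new step is to store the cheating prover inside such a purification of its conditional acceptance operator. This state hardly changes when the real verifier continues instead of stopping, and it can be updated without access to the memory of that verifier.

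The paper has the following structure. Section~\ref{S2} describes the test and states the main bound. Section~\ref{S3} treats the linear regime, where $l$ is proportional to $n$, and Section~\ref{S4} treats the constant regime, where $l$ is fixed. Section~\ref{S5} constructs the prover for one session. Section~\ref{S6} proves the theorems, and Section~\ref{S7} concludes. The lemmas of Section~\ref{S5} are proved in the appendices.

\section{Problem setting}\label{S2}

\subsection{Formulation}

An $m$-round verifier $V$, where $m\ge1$, has a private register $\sW$ and a message register $\sM$, both initially in the state $\ket0$. It is specified by unitaries $V_1,\dots,V_m$ and a projector $F$ on $\sW\sM$, all given by circuits. A prover $P$ has a register $\sP$ in some initial state and unitaries $P_1,\dots,P_m$ on $\sP\sM$. In round $t$, the verifier applies $V_t$ and sends $\sM$; the prover applies $P_t$ and returns $\sM$. After round $m$ the verifier measures $\{F,1-F\}$, and the outcome $F$ is called a failure. We denote its probability by $f(P)$.

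This model includes classical verifiers with private coins. Such a verifier generates its coins in $\sW$, computes reversibly, and records in $\sW$ every message that it sends or receives.

Fix a probability distribution $p=(p_0,\dots,p_{m+1})$ with positive entries, and define
\begin{equation}
\nu:=p_{m+1},\qquad \lambda:=1-\nu,\qquad \Lambda:=\sum_{t=0}^{m+1}\frac1{p_t}.
\end{equation}
The randomized test $V[p,n,l]$ runs $n$ sessions of $V$ on registers $\sW_j\sM_j$, $j=1,\dots,n$. It draws independent stopping times $T=(T_1,\dots,T_n)$ from $p$. The sessions that are active in round $t$ form the set
\[
J_t:=\{j: T_j\ge t\}.
\]
In round $t$ the test announces $J_t$ and runs that round in the active sessions. A session with $T_j\le m$ is forgiven, and a session with $T_j=m+1$ is checked at the end. The number of observed failures is thus the observable
\begin{equation}
L(T):=\sum_{j:\,T_j=m+1}F^{(j)},
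\end{equation}
where the superscript indicates the session. The test accepts when $L(T)\le l$, and $\Pi(T)$ denotes the projector onto this event. Each session is forgiven with probability $\lambda$, as in \cite{LZH}.

A prover $Q$ for this test has an initial state $\ket\psi$ on $\sP$ and unitaries $Q_t(J)$, given by circuits controlled on the set $J$. The unitary $Q_t(J)$ acts on $\sP$ and on the registers $\sM_j$ with $j\in J$. We may take $\ket\psi$ to be pure by adding a reference system that nobody touches. Round $t$ applies
\begin{equation}\label{Ut}
U_t(T):=Q_t(J_t)\prod_{j\in J_t}V_t^{(j)}.
\end{equation}
Write $U_{\le t}:=U_t\cdots U_1$ and $U_{>t}:=U_m\cdots U_{t+1}$, where an empty product is the identity. Let $\cH$ be the space of all the registers and let $\phi:=\ket\psi\ket0\in\cH$ be their initial state. The acceptance probability of $Q$ is
\[
\E\,\bra\phi U_{\le m}(T)^\dagger\,\Pi(T)\,U_{\le m}(T)\ket\phi .
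\]

\begin{remark}
The test has the same number of messages as $V$, and it is classical when $V$ is classical. If the prover speaks first in the original protocol, then $V_1$ is trivial and the announcement of $J_1$ can be omitted, since withholding it cannot help the prover.
\end{remark}

\subsection{Frequently used notations}

We write $a\wedge b:=\min\{a,b\}$ and apply this operation to vectors entrywise. Note that $U_{\le t}(T)$ depends only on $T\wedge t$. We use the function $h(a):=-a\ln a$, which is concave and nonnegative on $[0,1]$.

Two choices of $p$ are of particular interest. The uniform law has $\nu=1/(m+2)$ and $\Lambda=(m+2)^2$. The geometric law stops with probability $1/(4m)$ before each round and before the final check. This is the rule of \cite{Hai}, with a coin toss also before the first message. It has $\nu\ge1/2$ and $p_t\ge3/(16m)$ for $t\le m$, so that $\Lambda\le 6m(m+1)+2$.

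In asymptotic statements, all objects depend on a security parameter $k$. The number $n$ and the description lengths of $V$ and $p$ are polynomial in $k$. A prover is \emph{efficient} if its circuits have polynomial size; its initial state is arbitrary. We write $\negl(k)$ for a function that decays faster than every inverse polynomial. We say that $V$ is \emph{$\epsilon$-sound} if $f(P)\ge\epsilon-\negl(k)$ for every efficient quantum prover $P$. Circuits may use arbitrary one- and two-qubit gates with efficiently computable entries.

\subsection{A computational upper confidence limit}

The next theorem is our main result. It is proved in Section~\ref{S6} after the preparations of Section~\ref{S5}.

\begin{theorem}\label{main}
Suppose $0<\delta\le1$, $0<\eta<1$, and $V[p,n,l]$ accepts a prover $Q$ with probability at least $\delta$. Then there is a prover $P$ for $V$ such that
\begin{equation}\label{mainbound}
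f(P)\le\bigg(\sqrt{\frac{l}{\nu n}}+3\sqrt{\frac{\Lambda\ln\delta^{-1}}{n}}\bigg)^2+\eta .
\end{equation}
The prover $P$ uses $Q$ only through copies of its initial state and controlled calls to its unitaries and their inverses. The size of $P$ and the number of copies are polynomial in $n$, $1/\delta$, $1/\eta$, and the description lengths of $V$, $Q$, and $p$.
\end{theorem}

For comparison, the statistical upper confidence limit of \cite{LZH} equals $s+O(n^{-1/2})$ when $l=\lceil s\nu n\rceil$ and $\delta$ is fixed. For fixed $p$, Eq.~\eqref{mainbound} has the same form, and it is achieved by an efficient prover that interacts with the held-out session.

\section{Evaluations in the linear regime}\label{S3}

In this section the number of allowed failures is $l=\lfloor s\nu n\rfloor$.

\subsection{Soundness error}

\begin{theorem}\label{linear}
Suppose $V$ is $\epsilon$-sound and $0\le s<\epsilon$, where $s$ and $\epsilon$ may depend on $k$. Then $V[p,n,\lfloor s\nu n\rfloor]$ accepts every efficient quantum prover with probability at most
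\begin{equation}\label{linbound}
\exp\bigg[-\frac{n(\sqrt\epsilon-\sqrt s)^2}{9\Lambda}\bigg]+\negl(k).
\end{equation}
\end{theorem}

Theorem~\ref{linear} is derived from Theorem~\ref{main} in Section~\ref{S6}.

\subsection{Acceptance probability under independent play}

The condition $s<\epsilon$ is the right one, as the following proposition shows. The proposition also gives the completeness of the test.

\begin{proposition}\label{iid}
Suppose $f(P)\le\theta<s\le1$, and an independent copy of $P$ is run in each session. Then $V[p,n,\lfloor s\nu n\rfloor]$ rejects with probability at most $\exp[-\nu n(\sqrt s-\sqrt\theta)^2]$.
\end{proposition}

\begin{proof}
The number of observed failures is binomial with parameters $n$ and $\nu f(P)$. By the Chernoff bound, it exceeds $s\nu n$ with probability at most $\exp[-nD(\nu s\|\nu\theta)]$, where $D$ is the binary relative entropy. The claim follows from $D(a\|b)\ge(\sqrt a-\sqrt b)^2$.
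\end{proof}

\subsection{Number of required sessions}

\begin{corollary}\label{gap}
Consider an $m$-round argument whose honest prover fails with probability at most $\theta$ on true statements, and whose verifier is $\epsilon$-sound on false statements, where $\theta<\epsilon$. Let $p$ be uniform, let $\sqrt s=(\sqrt\theta+\sqrt\epsilon)/2$, and suppose
\begin{equation}
n\ge\frac{36(m+2)^2\ln\delta^{-1}}{(\sqrt\epsilon-\sqrt\theta)^2}.
\end{equation}
Then $V[p,n,\lfloor s\nu n\rfloor]$ has completeness error at most $\delta$ and soundness error at most $\delta+\negl(k)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{linear} and Proposition~\ref{iid}, and use $\nu\ge1/\Lambda$.
\end{proof}

In particular, if $\epsilon-\theta$ is at least an inverse polynomial, then polynomially many parallel sessions make both errors negligible.

\section{Evaluations in the constant regime}\label{S4}

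We now fix $l$. The choice $l=0$ is the usual parallel repetition of the random-terminating verifier, and it preserves perfect completeness.

\begin{corollary}\label{const}
Suppose $V$ is $\epsilon$-sound and $l<\epsilon\nu n$. Then $V[p,n,l]$ accepts every efficient quantum prover with probability at most
\[
\exp\bigg[-\frac{(\sqrt{\epsilon n}-\sqrt{l/\nu})^2}{9\Lambda}\bigg]+\negl(k).
\]
For $l=0$ and uniform $p$, this bound is
\begin{equation}\label{zero}
\exp\bigg[-\frac{\epsilon n}{9(m+2)^2}\bigg]+\negl(k).
\end{equation}
\end{corollary}

\begin{proof}
Take $s=l/(\nu n)$ in Theorem~\ref{linear}.
\end{proof}

The geometric law gives \eqref{zero} with a different absolute constant. In the other direction, suppose that some efficient prover has $f(P)=\epsilon$. Its independent copies pass $V[p,n,0]$ with probability $(1-\nu\epsilon)^n$, which is at least $\exp[-2\epsilon n/(m+2)]$ for uniform $p$. Hence the exponent in \eqref{zero} has the optimal dependence on $\epsilon$ and $n$.

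\section{Construction of the prover for one session}\label{S5}

Throughout this section, $Q$ and $\delta$ are as in Theorem~\ref{main}.

\subsection{Purification approach}

Let $\cK:=L^2[0,1]$. For an operator $0<X\le1$ on $\cH$, define $\Gamma(X):\cH\to\cK\otimes\cH$ by
\begin{equation}
(\Gamma(X)x)(u):=\gamma_u(X)x,\qquad \gamma_u(a):=\frac{a}{1-u+ua}\qquad(0\le u\le1).
\end{equation}
Operators on $\cH$ act on $\cK\otimes\cH$ through the second factor. Up to a change of variable, $\Gamma$ is the resolvent purification of \cite{OAI}. Appendix~\ref{A} gives a full proof of the properties that we need.

\begin{lemma}\label{pur}
The following statements hold.
\begin{enumerate}
\item[(a)] We have $\Gamma(X)^\dagger\Gamma(X)=X$, and $\Gamma(U^\dagger XU)=U^\dagger\Gamma(X)U$ for every unitary $U$. If $Y$ commutes with $X$, then $Y\Gamma(X)=\Gamma(X)Y$.
\item[(b)] Suppose $X$ is random, takes finitely many values with $0<X\le1$, and has mean $\bar X$. Then, for every $x\in\cH$,
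\[
\E\|(\Gamma(X)-\Gamma(\bar X))x\|^2\le\bra x h(\bar X)-\E\,h(X)\ket x .
\]
\end{enumerate}
\end{lemma}

To make the acceptance operators invertible, we fix $0<\kappa<1$ and put
\begin{equation}
\Pi_\kappa(T):=\kappa+(1-\kappa)\Pi(T),\qquad
G_t(T):=U_{>t}(T)^\dagger\,\Pi_\kappa(T)\,U_{>t}(T)\qquad(0\le t\le m).
\end{equation}
Then $\kappa\le G_t\le1$. We also define
\begin{equation}
d:=\E\bra\phi G_0(T)\ket\phi\ge\delta,\qquad \beta:=\sqrt{\frac{\Lambda\ln\delta^{-1}}{n}}.
\end{equation}

\subsection{Holding out one session}

Let $i$ be the session that is played with the real verifier. The prover simulates all other sessions. After round $t$, it keeps the following information about their stopping times:
\begin{equation}
\sigma_t:=\big(T_1\wedge(t+2),\dots,T_{i-1}\wedge(t+2),\ T_{i+1}\wedge t,\dots,T_n\wedge t\big).
\end{equation}
That is, it looks two rounds ahead in the sessions that precede $i$. The variable $\sigma_t$ is independent of $T_i$ and is a function of $\sigma_{t+1}$. On the event $\{\sigma_t=\sigma,\ T_i\ge t\}$, the unitary $U_{\le t}(T)$ is constant. We denote the corresponding vector $U_{\le t}(T)\phi$ by $\phi_t(\sigma)$.

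For $0\le t\le m$, define
\begin{align*}
B_t(\sigma)&:=\E[G_t\mid\sigma_t=\sigma,\ T_i=t],\\
B'_t(\sigma)&:=\E[G_t\mid\sigma_t=\sigma,\ T_i=t+1],\\
\bar B_t(\sigma)&:=\E[G_t\mid\sigma_t=\sigma,\ T_i\ge t].
\end{align*}
The vector that the prover tries to maintain after round $t$ is
\begin{equation}\label{Psi}
\Psi_t:=\sum_\sigma\sqrt{\Pr(\sigma_t=\sigma)}\;\ket\sigma\otimes\Gamma(B_t(\sigma))\,\phi_t(\sigma).
\end{equation}
Define $\Psi'_t$ and $\bar\Psi_t$ in the same way from $B'_t$ and $\bar B_t$. These vectors are not normalized. All of them depend on $i$, which we usually suppress. For a family $x=(x^{(1)},\dots,x^{(n)})$ of vectors, we use the norm
\[
\av{x}:=\Big(\frac1n\sum_{i=1}^n\|x^{(i)}\|^2\Big)^{1/2}.
\]

The following lemma says that, on average over $i$, it matters little whether the held-out session stops now or one step later. It is proved in Appendix~\ref{B}.

\begin{lemma}\label{stable}
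We have
\begin{equation}
\sum_{t=0}^m\av{\Psi_t-\Psi'_t}\le2\beta\sqrt d,
\qquad
\av{\Psi_0}\ge(1-\beta)\sqrt d .
\end{equation}
\end{lemma}

\subsection{Moves of the prover}

Fix $i$ and $0\le t\le m-1$. When $T_i\ge t+1$, Eq.~\eqref{Ut} factorizes as
\[
U_{t+1}(T)=U'_{t+1}(\sigma_{t+1})\,V_{t+1}^{(i)},
\]
where $U'_{t+1}$ consists of the moves of the other verifiers and of $Q$. Define
\begin{equation}\label{C}
C_t(\sigma):=\E\big[U'_{t+1}(\sigma_{t+1})^\dagger\,B_{t+1}(\sigma_{t+1})\,U'_{t+1}(\sigma_{t+1})\ \big|\ \sigma_t=\sigma\big].
\end{equation}
Since $G_t=U_{t+1}^\dagger G_{t+1}U_{t+1}$, the tower property gives
\begin{equation}\label{BC}
B'_t(\sigma)=V_{t+1}^{(i)\dagger}\,C_t(\sigma)\,V_{t+1}^{(i)}.
\end{equation}
When $T_i=t+1\le m$, session $i$ is inactive after round $t+1$ and is not checked. Therefore $B_{t+1}$, $U'_{t+1}$, and $C_t$ all act trivially on $\sW_i$. For the same reason, $B_0$ acts trivially on $\sW_i\sM_i$.

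Consider the two maps
\begin{align}
X_t&:=\sum_\sigma\ket\sigma\bra\sigma\otimes\Gamma(C_t(\sigma)),\\
X'_t&:=\sum_{\sigma,\sigma'}\sqrt{\Pr(\sigma_{t+1}=\sigma'\mid\sigma_t=\sigma)}\;
\ket{\sigma'}\bra\sigma\otimes\Gamma(B_{t+1}(\sigma'))\,U'_{t+1}(\sigma'),
\end{align}
where $\sigma$ ranges over the possible values of $\sigma_t$. Because $\sigma'$ determines $\sigma$, Lemma~\ref{pur}(a) and Eq.~\eqref{C} yield
\begin{equation}\label{gram}
X_t^\dagger X_t=X_t'^\dagger X'_t=\sum_\sigma\ket\sigma\bra\sigma\otimes C_t(\sigma),
\qquad \kappa\le C_t(\sigma)\le1 .
\end{equation}
For the unit vector $\chi_t:=\sum_\sigma\sqrt{\Pr(\sigma_t=\sigma)}\,\ket\sigma\otimes V_{t+1}^{(i)}\phi_t(\sigma)$, Eqs.~\eqref{Psi} and \eqref{BC} give
\begin{equation}\label{move}
X_t\chi_t=V_{t+1}^{(i)}\Psi'_t,\qquad X'_t\chi_t=\Psi_{t+1}.
\end{equation}

By \eqref{gram}, a partial isometry carries $X_t$ to $X'_t$. The next lemma states that the prover can implement it efficiently; see Appendix~\ref{Cc} for the proof. Let $\cK_D\subset\cK$ be the space of polynomials of degree less than $D$. Our circuits store only $\cK_D$, and in the analysis we extend them by the identity on its orthogonal complement. Ancillas in the state $\ket0$ are omitted from the notation.

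\begin{lemma}\label{impl}
Suppose $0<\xi<1$. There is an integer $D$, independent of $i$, with the following properties.
\begin{enumerate}
\item[(a)] There is a vector $\Theta_0$ with $\|\Theta_0-\Psi_0\|\le\xi$, and a circuit that prepares $\Theta_0/\|\Theta_0\|$ from one copy of $\ket\psi$ with heralded success probability $\|\Theta_0\|^2/D^2$. This circuit does not act on $\sW_i\sM_i$.
\item[(b)] For $0\le t\le m-1$, there is a unitary circuit $O_t$ that does not act on $\sW_i$ and satisfies $\|O_tX_t-X'_t\|\le\xi$.
\end{enumerate}
The number $D$ and the sizes of these circuits are polynomial in $n$, $1/\kappa$, $1/\xi$, and the description lengths of $V$, $Q$, and $p$. The circuits use $Q$ only as described in Theorem~\ref{main}.
\end{lemma}

\section{Proofs of Theorems \ref{main} and \ref{linear}}\label{S6}

\subsection{Proof of Theorem \ref{main}}

Put $s:=l/(\nu n)$. We may assume $\sqrt s+3\beta\le1$, since otherwise there is nothing to prove. Choose
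\begin{equation}\label{par}
\kappa:=\frac{\delta\eta^2}{100},\qquad \xi:=\frac{\eta\sqrt\delta}{10(m+2)}.
\end{equation}
The proof has four steps.

\medskip\noindent\textbf{Step 1:} We define $P$. Before the interaction, it chooses $i$ uniformly and runs the preparation of Lemma~\ref{impl}(a). If the preparation does not succeed, it starts again with a new $i$ and a new copy of $\ket\psi$. It gives up after $\lceil6D^2/(\delta\eta)\rceil$ attempts. After a success, it identifies the registers of the real verifier with $\sW_i\sM_i$. In round $t+1$ it receives $\sM_i$, applies $O_t$, and returns $\sM_i$. This prover has the required size.

By Lemmas~\ref{stable} and \ref{impl},
\begin{equation}\label{norm0}
\av{\Theta_0}\ge(1-\beta)\sqrt d-\xi\ge\Big(\frac23-\frac1{30}\Big)\sqrt\delta .
\end{equation}
One attempt therefore succeeds with probability $\av{\Theta_0}^2/D^2\ge\delta/(3D^2)$. Hence $P$ gives up with probability at most $e^{-2/\eta}\le\eta/2$.

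Let $f_0$ be the failure probability of $P$ given that it does not give up, and define
\[
\Theta_{t+1}:=O_tV_{t+1}^{(i)}\Theta_t\qquad(0\le t\le m-1).
\]
Given a successful preparation, the index $i$ has probability proportional to $\|\Theta_0^{(i)}\|^2$. Consequently,
\begin{equation}\label{f0}
\sqrt{f_0}\;\av{\Theta_0}=\av{F^{(i)}\Theta_m}.
\end{equation}

\medskip\noindent\textbf{Step 2:} We compare $\Theta_m$ with $\Psi'_m$. By \eqref{move} and Lemma~\ref{impl}(b), we have $\|O_tV_{t+1}^{(i)}\Psi'_t-\Psi_{t+1}\|\le\xi$. Since $O_tV_{t+1}^{(i)}$ is unitary,
\[
\av{\Theta_{t+1}-\Psi_{t+1}}\le\av{\Theta_t-\Psi_t}+\av{\Psi_t-\Psi'_t}+\xi .
\]
Summing over $t$ and applying Lemma~\ref{stable}, we obtain
\begin{equation}\label{track}
\av{\Theta_m-\Psi'_m}\le(m+1)\xi+\sum_{t=0}^m\av{\Psi_t-\Psi'_t}\le(m+1)\xi+2\beta\sqrt d .
\end{equation}

\medskip\noindent\textbf{Step 3:} We bound the weight of a failure in $\Psi'_m$. The operator $B'_m(\sigma)$ is an average of the operators $\Pi_\kappa(T)$, so it commutes with $F^{(i)}$. Write $\phi_T:=U_{\le m}(T)\phi$. Lemma~\ref{pur}(a) gives
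\[
\|F^{(i)}\Psi'_m\|^2=\E\big[\bra{\phi_T}F^{(i)}\Pi_\kappa(T)\ket{\phi_T}\ \big|\ T_i=m+1\big].
\]
The event $T_i=m+1$ has probability $\nu$, so averaging over $i$ yields
\begin{equation}\label{idealfail}
\av{F^{(i)}\Psi'_m}^2=\frac1{\nu n}\,\E\bra{\phi_T}L(T)\Pi_\kappa(T)\ket{\phi_T}\le sd+\kappa .
\end{equation}
The inequality follows from $L\Pi_\kappa\le l\,\Pi_\kappa+\kappa L$ and $\E\bra{\phi_T}L(T)\ket{\phi_T}\le\nu n$.

\medskip\noindent\textbf{Step 4:} Eqs.~\eqref{norm0}--\eqref{idealfail} imply
\[
\sqrt{f_0}\,\big[(1-\beta)\sqrt d-\xi\big]\le\sqrt{sd}+\sqrt\kappa+2\beta\sqrt d+(m+1)\xi .
\]
Using $f_0\le1$, $d\ge\delta$, and \eqref{par}, we find
\[
\sqrt{f_0}\le\sqrt s+3\beta+\frac{\sqrt\kappa+(m+2)\xi}{\sqrt d}\le\sqrt s+3\beta+\frac\eta5 .
\]
Since $\sqrt s+3\beta\le1$, it follows that $f_0\le(\sqrt s+3\beta)^2+\eta/2$. Adding the probability of giving up proves \eqref{mainbound}. \qed

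\subsection{Proof of Theorem \ref{linear}}

Let $\delta_0$ be the exponential term in \eqref{linbound}. Suppose the claim is false. Then there are an efficient prover and a polynomial $q=q(k)\ge1$ such that the prover is accepted with probability at least $\delta:=\delta_0+1/q$ for infinitely many $k$. For these $k$, put
\[
a:=\sqrt\epsilon-\sqrt s=3\sqrt{\frac{\Lambda\ln\delta_0^{-1}}n},\qquad
b:=3\sqrt{\frac{\Lambda\ln\delta^{-1}}n}.
\]
Since $\ln(\delta/\delta_0)\ge\ln(1+1/q)\ge1/(2q)$ and $\Lambda\ge1$, we have
\[
\epsilon-(\sqrt s+b)^2=(\sqrt s+a)^2-(\sqrt s+b)^2\ge a^2-b^2\ge\frac{2}{qn}.
\]
Apply Theorem~\ref{main} with $\eta=1/(2qn)$. Both $1/\delta$ and $1/\eta$ are polynomially bounded, so the resulting prover $P$ is efficient. It satisfies $f(P)\le\epsilon-1/(qn)$ for infinitely many $k$, which contradicts the $\epsilon$-soundness of $V$. \qed

\section{Conclusion}\label{S7}

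We have shown that randomly forgiving the prover makes parallel repetition work for every interactive argument against quantum provers. The method keeps the number of messages, keeps a classical verifier classical, tolerates imperfect completeness, and adds no assumption. Theorem~\ref{main} can be read as a computational counterpart of the upper confidence limit of \cite{LZH}.

One quantitative question remains. Our exponent has order $\epsilon n/m^2$, whereas the order $\epsilon n/m$ holds for classical provers \cite{BHT}. The extra factor arises in \eqref{track}, where the errors of the rounds are added as amplitudes. We have not determined whether a different reduction can avoid it.

\appendix

\section{Proof of Lemma \ref{pur}}\label{A}

For $0<a\le1$, direct integration gives
\begin{equation}\label{ints}
\int_0^1\gamma_u(a)^2\,du=a,\qquad
\int_0^1\frac{\gamma_u(a)-a}{u}\,du=\int_0^1\frac{a(1-a)}{1-u+ua}\,du=h(a).
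\end{equation}
Item (a) follows from the first identity and the functional calculus.

For item (b), fix $0<u<1$ and put $c:=(1-u)/u$, $R:=(X+c)^{-1}$, and $\bar R:=(\bar X+c)^{-1}$. Then $\gamma_u(X)=(1-cR)/u$. Expanding the product, we have
\[
(R-\bar R)(X+c)(R-\bar R)=R-\bar R+\bar R(X-\bar X)\bar R .
\]
The left side is at least $c(R-\bar R)^2$, and the last term on the right has mean zero. Hence $c\,\E(R-\bar R)^2\le\E R-\bar R$. Multiplying by $c/u^2$ and using $\E X=\bar X$, we obtain
\[
\E\big(\gamma_u(X)-\gamma_u(\bar X)\big)^2
\le\frac{\gamma_u(\bar X)-\E\,\gamma_u(X)}u
=\frac{\gamma_u(\bar X)-\bar X}u-\E\,\frac{\gamma_u(X)-X}u .
\]
Integrating over $u$ with the second identity in \eqref{ints} proves item (b). \qed

\section{Proof of Lemma \ref{stable}}\label{B}

\noindent\textbf{Step 1:} We bound the total entropy. For $0\le t\le m+2$, define
\[
A_t:=\E[G_0\mid T\wedge t],\qquad H_t:=\E\bra\phi h(A_t)\ket\phi\ge0 .
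\]
The operators $A_t$ form a martingale, so Lemma~\ref{pur}(b) shows that $H_t$ is nonincreasing in $t$. The operator $A_0$ is not random, and $\bra\phi A_0\ket\phi=d$. Jensen's inequality for its spectral distribution in $\phi$ gives $H_0\le h(d)\le d\ln\delta^{-1}$. Thus the nonnegative numbers $\Delta_t:=(H_t-H_{t+2})/n$ satisfy
\begin{equation}\label{budget}
\Delta_0\le\frac{d\ln\delta^{-1}}n,\qquad
\sum_{t=0}^m\Delta_t\le\frac{H_0+H_1}n\le\frac{2d\ln\delta^{-1}}n .
\end{equation}

\medskip\noindent\textbf{Step 2:} We divide this entropy among the sessions. Fix $0\le t\le m$. For $0\le i\le n$, let $\cF_i$ be the information consisting of $T\wedge t$ and of $T_j\wedge(t+2)$ for $j\le i$. Put $N_i:=\E[G_0\mid\cF_i]$. This is a martingale from $N_0=A_t$ to $N_n=A_{t+2}$. Applying Lemma~\ref{pur}(b) conditionally on $\cF_{i-1}$ and summing over $i$, we obtain
\begin{equation}\label{chain}
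\frac1n\sum_{i=1}^n\E\|(\Gamma(N_i)-\Gamma(N_{i-1}))\phi\|^2\le\Delta_t .
\end{equation}

Fix $i$. The event $\{\sigma_t=\sigma,\ T_i\ge t\}$ is an atom of $\cF_{i-1}$. On this atom $U:=U_{\le t}(T)$ is constant and $G_0=U^\dagger G_tU$, so $N_{i-1}=U^\dagger\bar B_t(\sigma)U$. Its subevents $T_i=t$ and $T_i=t+1$ are atoms of $\cF_i$. They have probabilities $p_t\Pr(\sigma_t=\sigma)$ and $p_{t+1}\Pr(\sigma_t=\sigma)$, and on them $N_i$ equals $U^\dagger B_t(\sigma)U$ and $U^\dagger B'_t(\sigma)U$, respectively. We keep only these events in \eqref{chain} and remove $U^\dagger$ by Lemma~\ref{pur}(a). The result is
\begin{equation}\label{two}
p_t\av{\Psi_t-\bar\Psi_t}^2+p_{t+1}\av{\Psi'_t-\bar\Psi_t}^2\le\Delta_t .
\end{equation}

\medskip\noindent\textbf{Step 3:} By \eqref{two}, the triangle inequality, and the Cauchy--Schwarz inequality,
\[
\av{\Psi_t-\Psi'_t}\le\sqrt{\Delta_t\,(p_t^{-1}+p_{t+1}^{-1})}.
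\]
A second application of the Cauchy--Schwarz inequality, together with \eqref{budget}, gives
\[
\sum_{t=0}^m\av{\Psi_t-\Psi'_t}\le\sqrt{\frac{2d\ln\delta^{-1}}n\cdot2\Lambda}=2\beta\sqrt d .
\]
Finally, $\|\bar\Psi_0\|^2=d$ for every $i$, because the condition $T_i\ge0$ always holds. Eqs.~\eqref{budget} and \eqref{two} give $\av{\Psi_0-\bar\Psi_0}\le\sqrt{\Delta_0/p_0}\le\beta\sqrt d$, which proves the second claim. \qed

\section{Proof of Lemma \ref{impl}}\label{Cc}

Let $X$ be a linear map between two subspaces of a quantum register, both of which have efficient reflections. We call a unitary circuit an \emph{$\alpha$-encoding} of $X$ if its compression from the first subspace to the second equals $X/\alpha$. Ancillas are required to be in the state $\ket0$ in both subspaces. Encodings of products, of linear combinations, and of averages are obtained by the standard constructions \cite{GSLW}. We use one further result.

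\begin{lemma}[Singular vector transformation \cite{GSLW}]\label{svt}
Suppose $X$ has an $\alpha$-encoding and $X^\dagger X\ge b^2$ on its domain, where $b>0$. For $0<\zeta<1/2$, there is a unitary circuit whose restriction to the domain of $X$ is within $\zeta$, in operator norm, of the isometry $X(X^\dagger X)^{-1/2}$. It uses the encoding, its inverse, and the two reflections $O((\alpha/b)\ln\zeta^{-1})$ times.
\end{lemma}

\noindent\textbf{Step 1:} We encode the conditional acceptance operators. Let $Z(\sigma)$ be $B_t(\sigma)$ or $C_t(\sigma)$. It is an average of operators $U^\dagger\Pi_\kappa(T)U$, where $U$ is an explicit circuit and $T_i\le m$ is fixed. The average is over the conditional law of $(T_j)_{j\ne i}$ given $\sigma_t=\sigma$, which is an explicit product distribution. Moreover, $\Pi_\kappa$ and $1-\Pi_\kappa$ are convex combinations of the projectors $0$, $1$, $\Pi$, and $1-\Pi$. Preparing the conditional law coherently therefore gives $1$-encodings of $Z(\sigma)$ and $1-Z(\sigma)$, controlled on $\sigma$. These circuits never apply $V^{(i)}$ or $F^{(i)}$, so they do not act on $\sW_i$. For $Z=B_0$ they do not act on $\sM_i$ either.

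\medskip\noindent\textbf{Step 2:} We encode the purification. Let $e_r\in\cK$ be the function $u\mapsto u^r$. Expanding $\gamma_u$ as a geometric series suggests the truncation
\[
\Gamma_D(Z):=\sum_{r=0}^{D-1}e_r\otimes Z(1-Z)^r .
\]
At an eigenvalue $a\in[\kappa,1]$ of $Z$, the remainder is the function $u^D(1-a)^D\gamma_u(a)$. Its norm in $\cK$ is at most $(1-\kappa)^D$. Put $\zeta:=\min\{\xi^2/81,\kappa/4\}$, and let $D$ be the least power of two with $D\ge\kappa^{-1}\ln\zeta^{-1}$. Then
\begin{equation}\label{trunc}
\|\Gamma(Z)-\Gamma_D(Z)\|\le\zeta .
\end{equation}
We identify $\cK_D$ with a register of $\log_2D$ qubits through the normalized shifted Legendre polynomials. The vectors $e_r$ have norm at most one and explicit coordinates in this basis. Hence each term of $\Gamma_D(Z)$ has a $1$-encoding, and their sum has a $D$-encoding.

To prove item (a), prepare $\sum_\sigma\sqrt{\Pr(\sigma_0=\sigma)}\,\ket\sigma\otimes\phi$, apply the encoding of $\Gamma_D(B_0(\sigma))$, and measure its ancillas. Success produces, up to normalization, the vector $\Theta_0$ obtained from $\Psi_0$ by replacing $\Gamma$ with $\Gamma_D$. It has probability $\|\Theta_0\|^2/D^2$, and \eqref{trunc} gives $\|\Theta_0-\Psi_0\|\le\zeta\le\xi$.

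\medskip\noindent\textbf{Step 3:} We construct $O_t$. Let $Y$ and $Y'$ be obtained from $X_t$ and $X'_t$ by replacing $\Gamma$ with $\Gamma_D$. The map
\[
\ket\sigma\mapsto\sum_{\sigma'}\sqrt{\Pr(\sigma_{t+1}=\sigma'\mid\sigma_t=\sigma)}\,\ket{\sigma'}
\]
is a product of isometries on the individual entries of $\sigma$, so it has an efficient circuit. By Step 2, both $Y$ and $Y'$ have $D$-encodings that do not act on $\sW_i$. By \eqref{trunc},
\[
\|Y-X_t\|\le\zeta,\qquad\|Y'-X'_t\|\le\zeta .
\]
Together with \eqref{gram}, this shows that the singular values of $Y$ and $Y'$ lie in $[\sqrt\kappa/2,\,2]$ and that $\|Y^\dagger Y-Y'^\dagger Y'\|\le6\zeta$. Write $|Y|:=(Y^\dagger Y)^{1/2}$. The inequality $\|\sqrt A-\sqrt{A'}\|\le\|A-A'\|^{1/2}$ for positive operators gives
\[
\big\|\,|Y|-|Y'|\,\big\|\le\sqrt{6\zeta}.
\]

Let $S$ and $S'$ be the circuits that Lemma~\ref{svt} provides for $Y$ and $Y'$ with precision $\zeta$. Then
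\[
\big\|S^\dagger Y-|Y|\big\|\le2\zeta,\qquad \big\|S'|Y'|-Y'\big\|\le2\zeta .
\]
The unitary $O_t:=S'S^\dagger$ has polynomial size and does not act on $\sW_i$. The triangle inequality yields
\[
\|O_tX_t-X'_t\|\le\zeta+2\zeta+\sqrt{6\zeta}+2\zeta+\zeta\le9\sqrt\zeta\le\xi ,
\]
which proves item (b). \qed

\end{document}
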